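\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\inr}[2]{\langle #1, #2 \rangle}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Sens}{Sens}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Noise Stability and Monotone Threshold Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Benjamini, Kalai and Schramm conjectured that a monotone threshold circuit of
size $M$ and depth $D$ is stable under noise of rate about $(\log M)^{-(D-1)}$.
A later version of the conjecture asks only for the rate $(\log M)^{-100D}$.

We disprove the first version for every $D \ge 3$ and the second for every
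$D \ge 12$. Our circuits have unweighted gates, and they are noise sensitive at
any rate much larger than $(\log M)^{-(2^{D-1}-1)}$.

We also prove the conjecture at depth two, with the optimal rate $1/\log M$,
when the bottom gates are unweighted and the top gate has arbitrary non-negative
weights. Thus for unweighted circuits the original conjecture holds if and only
if $D \le 2$. The proof builds on the connection, due to Mossel and Neeman,
between noise stability and the correlation of random restrictions with
half-spaces.
\end{abstract}

\section{Introduction}

Benjamini, Kalai and Schramm~\cite{BKS} proved that half-spaces are uniformly
noise stable. They conjectured that a bounded number of layers of half-spaces
with non-negative weights can amplify noise no more than the same number of
layers of AND and OR gates. We show that this fails from depth three onwards,
and we use the random restriction method of Mossel and Neeman~\cite{MN} to prove
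it for unweighted circuits of depth two.

We begin by stating the conjecture and our two results, and then relate them to
earlier work.

\subsection{The conjecture}

Let $X$ be uniform on $\{-1,1\}^n$, and obtain $X^t$ from $X$ by independently
resampling each coordinate with probability $1-e^{-t}$. The Bonami-Beckner
semigroup is $P_t f(x) = \E[f(X^t) \mid X = x]$; it multiplies the Fourier
coefficient $\hat f(S)$ by $e^{-t|S|}$. For $f: \{-1,1\}^n \to \{0,1\}$, set
\[
  \Sens_t(f) = \Pr(f(X) \ne f(X^t)) = 2\E[f(f - P_t f)].
\]
Following~\cite{BKS}, we also define
\[
  J(f) = \sum_{S \ne \emptyset} \frac{\hat f(S)^2}{|S|}
       = \int_0^\infty \Cov(f, P_t f)\,dt.
\]
The integrand is non-negative and non-increasing, so
\begin{equation}\label{eq:J}
  \Var(f) - \tfrac12 \Sens_t(f) = \Cov(f, P_t f) \le J(f)/t.
\end{equation}

A \emph{monotone threshold gate} with inputs $y_1, \dots, y_m$ outputs the
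indicator of $\sum_j a_j y_j \ge b$, where $a_j \ge 0$ and $b \in \R$. It is
\emph{unweighted} if its inputs are distinct and every $a_j$ is $1$. The
\emph{size} of a circuit is its number of gates. Call an exponent $\alpha$
\emph{admissible} at depth $D$ if for every $\eps > 0$ there is a $c > 0$ such
that
\[
  \Sens_t(f) \le \eps \quad \text{for all } t \le c(\log M)^{-\alpha}
\]
whenever $M \ge 2$ and $f$ has a monotone threshold circuit of depth $D$ and
size at most $M$.

The conjecture of~\cite[Conjecture 7.3]{BKS} is that $1/J(f) = O((\log M)^{D-1})$
for such $f$, when $\Var(f)$ is bounded away from zero.\footnote{The formula is
printed in~\cite{BKS} with $J(f)$ in place of $1/J(f)$. Since $J(f) \le \Var(f)
\le 1/4$, it has content only as a bound on $1/J(f)$ for non-degenerate $f$.}
By~\eqref{eq:J}, this would follow if $D-1$ were admissible. In his ICM lecture,
Kalai~\cite[Conjecture 9]{Kalai} stated the conjecture as stability under noise
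of rate $(\log M)^{-100D}$, and remarked that the constant $100$ is negotiable.

\subsection{Depth three and higher}

Our first result says that the exponent has to grow exponentially with the
depth. Its quantitative version is Theorem~\ref{thm:deep}.

\begin{theorem}\label{thm:deep-intro}
  For every $D \ge 2$ and all sufficiently large $M$, there is a circuit of
  unweighted monotone threshold gates, of depth $D$ and with at most $M$ gates
  and at most $M$ wires, whose output $f$ satisfies $\Var(f) \ge 1/5$ and
  \[
    J(f) \le C_D (\log M)^{-(2^{D-1}-1)}.
  \]
\end{theorem}

By~\eqref{eq:J}, the bits $f(X)$ and $f(X^t)$ are asymptotically independent
when $t(\log M)^{2^{D-1}-1} \to \infty$. Now, $2^{D-1}-1$ exceeds $D-1$ for
$D \ge 3$, and it exceeds $100D$ for $D \ge 12$. Hence both versions of the
conjecture are false, and no constant in place of $100$ repairs the second one.

\subsection{Depth two}

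At depth two the exponents $D-1$ and $2^{D-1}-1$ agree. Here we consider
functions of the form
\begin{equation}\label{eq:circuit}
  f = 1_{\{F \ge 0\}}, \qquad F = \sum_{j=1}^M a_j h_j - \theta, \qquad
  h_j(x) = 1_{\{\sum_{i \in T_j} x_i \ge b_j\}},
\end{equation}
with arbitrary $a_j > 0$, real $\theta$ and $b_j$, and non-empty
$T_j \subset \{1, \dots, n\}$.

\begin{theorem}\label{thm:two-intro}
  For every $\eps > 0$ there is a $c(\eps) > 0$ such that if $M \ge 2$, $f$ has
  the form~\eqref{eq:circuit}, and $t \le c(\eps)/\log M$, then
  $\Sens_t(f) \le \eps$.
\end{theorem}

The rate $1/\log M$ is optimal by Theorem~\ref{thm:deep-intro}. Together, the
two theorems show that for circuits of unweighted gates, the conjecture
of~\cite{BKS} is true exactly when $D \le 2$.

The proof starts from the main idea of~\cite{MN}: a random restriction moves
Fourier weight down to the first level, where it amounts to correlation with a
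half-space. We use this at many scales at once. If $f$ as in~\eqref{eq:circuit}
is sensitive at rate $t$, we show that a restriction leaving a fraction $q$ of
the coordinates free has substantial first-level weight, for \emph{every} $q$
with $t \ll q \ll 1/\log M$. Different scales $q$ draw on different parts of the
spectrum of $f$, so there can only be boundedly many of them.

Two questions are not settled here. We do not prove Theorem~\ref{thm:two-intro}
for weighted bottom gates, and for $D \ge 3$ we do not decide whether some
finite exponent is admissible.

\subsection{Motivation and earlier work}

The conjecture is related to several lines of work.

\begin{itemize}
\item
For circuits of AND, OR and NOT gates, the exponent $D-1$ is
correct~\cite{LMN,Boppana}. A converse statement, also conjectured
in~\cite{BKS}, was disproved in~\cite{OW,RST}; that is a different problem from
ours. For monotone threshold circuits, Yao~\cite{Yao} and H{\aa}stad and
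Goldmann~\cite{HG} proved lower bounds on size, which do not address noise
stability.

\item
Peres~\cite{Peres} showed that $\Sens_t = O(\sqrt t)$ for a half-space, and
Kane~\cite{Kane} showed that $\Sens_t = O(\sqrt{t \log M})$ for an intersection
of $M$ half-spaces. The closest result to Theorem~\ref{thm:two-intro} that we
know is due to Qin, Yao, Zhao and Zhou~\cite{QYZZ}, who obtained
$O(k\sqrt{t\log(M/k)})$ for a $k$-out-of-$M$ threshold of half-spaces with
$k \le M/2$. These results allow arbitrary half-spaces, but for a majority gate
at the top the last one needs $t \ll M^{-2}$.

\item
Stability gives average-case lower bounds. Let $f$, $\eps$ and $t$ be as in
Theorem~\ref{thm:two-intro}, and let $g$ be $\{0,1\}$-valued with
$\Var(P_t g) \le \eps$. Then
\[
  |\Cov(f,g)| \le |\Cov(f, P_t g)| + |\Cov(f - P_t f, g)| \le \sqrt\eps.
\]
Crossing events in critical planar percolation are sensitive to polynomially
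small noise~\cite{SS}. A circuit of the form~\eqref{eq:circuit} therefore needs
size $\exp(n^{\Omega(1)})$ just to have constant correlation with them.
Stability also implies that the algorithm of~\cite{LMN} learns these circuits to
any constant accuracy, under the uniform distribution, in time $n^{O(\log M)}$.
\end{itemize}

\section{Circuits of depth two}

Let $\partial_i g(x)$ be half of the difference between the values of $g$ with
$x_i$ set to $1$ and to $-1$. Then $\hat g(i) := \hat g(\{i\}) = \E\partial_i g$,
and $g$ is monotone if and only if $\partial_i g \ge 0$ for all $i$. Write
$w_1(g) = \sum_i \hat g(i)^2$, and let $\calL$ be the operator that multiplies
$\hat g(S)$ by $|S|$. We will use the standard identities
\[
  \E[g \calL h] = \sum_i \E[\partial_i g\, \partial_i h], \qquad
  \frac{d}{ds} P_s = -\calL P_s, \qquad
  \partial_i P_s = e^{-s} P_s \partial_i .
\]

For $z \in \{-1,0,1\}^n$, the restriction $g_z$ is obtained from $g$ by fixing
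$x_i = z_i$ whenever $z_i \ne 0$; the other coordinates are \emph{free}.
Throughout this section, $Z$ is obtained from $X$ by independently replacing
each coordinate with $0$ with probability $q$.

\begin{theorem}\label{thm:two}
  For every $0 < \eps < 1/4$ there is a constant $C_\eps$ such that for any $f$
  of the form~\eqref{eq:circuit}, any $0 < q \le 1/2$ and any $0 < t \le q/2$,
  \[
    \Sens_t(f) \le 4\eps + C_\eps \left( \sqrt{\E w_1(f_Z)} + (t/q)^{1/5}
    + \sqrt{M e^{-1/q}} \right).
  \]
\end{theorem}

By~\cite[Section 3.1]{MN}, every $[0,1]$-valued $g$ has covariance at least
$c\,w_1(g)$ with some half-space, where $c > 0$ is universal. So
Theorem~\ref{thm:two} says that if $f$ is sensitive at rate $t$, then its
restrictions at the intermediate scales $q$ are correlated with half-spaces.

\subsection{Two examples}

Theorem~\ref{thm:two} would be false with $f$ in place of $f_Z$. Indeed, the
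tribes function of~\cite{BL} has the form~\eqref{eq:circuit} and
$w_1(f) \to 0$, and its restrictions acquire constant first-level weight only
when $q$ is of order $1/\log M$. Repeating the proof in
Section~\ref{sec:scales} without restrictions would show that it is stable at
some rate $c/\log M$, which is true, but would give no information on where its
spectrum lies; the sum over scales in that section is what makes the term
$\E w_1(f_Z)$ small for \emph{every} $f$, including majority, for which $w_1(f)$
is a constant.

The positivity of the $a_j$ is essential. Parity is an alternating sum of $n$
unweighted gates, and it is sensitive at rate $1/n$.

\subsection{Proof of Theorem~\ref{thm:two}}

Call an unweighted gate $h$ on $r \ge 1$ of the variables \emph{$\kappa$-central}
if $\hat h(i) \ge \kappa/\sqrt r$ for each of its inputs $i$. A
\emph{$\kappa$-central sum} is a positive linear combination (possibly empty) of
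$\kappa$-central gates.

The proof has two steps. In the first, we show that if $F$ contains a central
sum and $w_1(f)$ is small, then noise can change the sign of $F$ only by making
a large jump. In the second, we show that large jumps across zero are rare,
because a pivotal gate is likely to be central after a random restriction.

\begin{proposition}\label{prop:jump}
  For every $\kappa > 0$ there are $\gamma, C > 0$ with the following property.
  Let $H$ be a $\kappa$-central sum, let $F: \{-1,1\}^n \to \R$ be such that
  $F - H$ is monotone, and let $f = 1_{\{F \ge 0\}}$. Then for all $\eta > 0$,
  \[
    \Pr\Big(f(X) \ne f(X^\eta),\ |F(X) - F(X^\eta)| < 4\gamma\sqrt{w_1(H)}\Big)
    \le C\big(\sqrt{w_1(f)} + \sqrt\eta\big).
  \]
\end{proposition}

We need two lemmas about central sums. The first is a semigroup computation in
the style of Ledoux~\cite{Ledoux}.

\begin{lemma}\label{lem:cov}
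  There is a constant $A = A(\kappa) \ge 1$ such that for any $\kappa$-central
  sum $H$, any monotone $g$ and any $\eta \in (0, \infty]$,
  \[
    \E[g(H - P_\eta H)] \le A \min\{1, \sqrt\eta\} \sum_i \hat g(i) \hat H(i).
  \]
\end{lemma}

For $\eta = \infty$, the left hand side is $\Cov(g,H)$.

\begin{proof}
  By linearity we may assume that $H$ is a single $\kappa$-central gate $h$ with
  $r$ inputs. If $i$ is an input, then $2\partial_i h$ is the indicator that the
  other $r-1$ inputs have one particular sum. Given $X = x$, the coordinates of
  $X^s$ are independent, and each has a characteristic function of modulus
  $(1 - \beta\sin^2 u)^{1/2}$, where $\beta = 1 - e^{-2s}$. By Fourier inversion,
  \[
    P_s \partial_i h(x)
    \le \frac{1}{4\pi}\int_{-\pi}^{\pi} e^{-(r-1)\beta \sin^2(u)/2}\,du
    \le \frac{C}{\sqrt{r\beta}} \le \frac{C\,\hat h(i)}{\kappa\sqrt{\beta}}
  \]
  for a universal constant $C$. If $i$ is not an input then $\partial_i h = 0$.
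  Since $\partial_i g \ge 0$,
  \begin{align*}
    \E[g(h - P_\eta h)]
    &= \int_0^\eta e^{-s} \sum_i \E[\partial_i g\, P_s \partial_i h]\,ds \\
    &\le \frac C\kappa \sum_i \hat g(i) \hat h(i)
       \int_0^\eta \frac{e^{-s}\,ds}{\sqrt{1-e^{-2s}}}.
  \end{align*}
  The last integral is $\arccos(e^{-\eta}) \le \min\{\pi/2, \sqrt{2\eta}\}$.
\end{proof}

The second lemma says that the fluctuations of a central sum are not due to rare
events. We write $u_+ = \max\{u, 0\}$.

\begin{lemma}\label{lem:l1}
  If $H$ is a $\kappa$-central sum and $B = 1 + \sqrt{2A}$, then
  \[
    \E (H - \E H)_+ \ge \frac{\sqrt{w_1(H)}}{4B}.
  \]
\end{lemma}

\begin{proof}
  Assume that $\sigma = \sqrt{w_1(H)}$ is positive. Put $v_i = \hat H(i)/\sigma
  \in [0,1]$ and $\ell(x) = \sum_i v_i x_i$, so that $\Cov(\ell, H) = \sigma$.
  Let $g = \max\{-B, \min\{B, \ell\}\}$. Then
  \[
    0 \le \partial_i(\ell - g) \le v_i 1_{\{|\ell - v_i x_i| > B-1\}},
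  \]
  and Chebyshev's inequality gives $\E\partial_i(\ell - g) \le v_i/(2A)$. By
  Lemma~\ref{lem:cov}, $\Cov(\ell - g, H) \le \sigma/2$. Therefore
  \[
    \sigma/2 \le \Cov(g,H) \le B\,\E|H - \E H| = 2B\,\E(H - \E H)_+ . \qedhere
  \]
\end{proof}

Recall Harris's inequality: monotone functions on the cube have non-negative
covariance. Recall also Strassen's theorem: if $\E g(Y) \le \E g(Y')$ for all
monotone $g$, then $Y$ and $Y'$ can be coupled so that $Y \le Y'$. The use of
Harris's inequality below, to compare a Lipschitz function of $H$ with $H$
itself, goes back to Newman~\cite{Newman}.

\begin{proof}[Proof of Proposition~\ref{prop:jump}]
  Let $\sigma = \sqrt{w_1(H)}$; if $\sigma = 0$ there is nothing to prove. Write
  $\bar H = H - \E H$ and $m = \E \bar H_+$. By Lemma~\ref{lem:l1},
  $m \ge \sigma/(4B)$. Take $\gamma = 1/(64B)$, so that $4\gamma\sigma \le m/4$.

  The function $\phi = (\bar H - m/2)_+$ is monotone and has mean at least
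  $m/2$. By Harris's inequality and Strassen's theorem, there is a random
  $X^+ \ge X$ with density $\phi/\E\phi$. In particular, $\bar H(X^+) > m/2$.
  Since $f$ and $\bar H - \phi$ are monotone, Harris's inequality and
  Lemma~\ref{lem:cov} give
  \[
    \Pr(f(X^+) \ne f(X)) = \frac{\Cov(f,\phi)}{\E\phi}
    \le \frac 2m \Cov(f,H) \le 8AB\sqrt{w_1(f)}.
  \]
  Write $Y = X^\eta$. In the same way, using the density $(-\bar H)_+/m$, we
  find a random $Y^- \le Y$ with $\bar H(Y^-) < 0$ and
  $\Pr(f(Y^-) \ne f(Y)) \le 4AB\sqrt{w_1(f)}$. Moreover, Lemma~\ref{lem:cov}
  with $g = H$ gives $\E(H(X) - H(Y))^2 \le 2A\sqrt\eta\,\sigma^2$, and so
  \[
    \Pr(|H(X) - H(Y)| > m/4) \le 512AB^2\sqrt\eta.
  \]

  Suppose that none of these three events occurs, and that $f(X) = 0$ and
  $f(Y) = 1$. Then $F(X^+) < 0 \le F(Y^-)$. Because $F - H$ is monotone,
  \begin{align*}
    F(X) &\le F(X^+) - \bar H(X^+) + \bar H(X) < \bar H(X) - m/2, \\
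    F(Y) &\ge F(Y^-) - \bar H(Y^-) + \bar H(Y) > \bar H(Y).
  \end{align*}
  Hence $F(Y) - F(X) > m/4 \ge 4\gamma\sigma$. Since $(X,Y)$ is exchangeable,
  the case $f(X) = 1$, $f(Y) = 0$ only doubles the resulting bound.
\end{proof}

We turn to the second step. Call a gate $1_{\{\sum_{i \in T} x_i \ge b\}}$
\emph{moderate} if $b^2 \le 2|T|/q$. It is important that the next lemma holds
for every pivotal $x$, and not merely for most of them.

\begin{lemma}\label{lem:central}
  For every $\eps > 0$ there is a $\kappa = \kappa(\eps) > 0$ such that if $h$
  is moderate and $\partial_i h(x) > 0$, then
  \[
    \Pr(h_Z \text{ is $\kappa$-central} \mid X = x,\ Z_i = 0) \ge 1 - \eps/2.
  \]
\end{lemma}

\begin{proof}
  We work conditionally on $X = x$ and $Z_i = 0$. Since $\partial_i h(x) > 0$,
  we have $i \in T$ and
  $|\sum_{k \in T \setminus \{i\}} x_k| \le |b| + 1 \le 3\sqrt{|T|/q}$.
  Let $r$ be the number of free coordinates in $T$, and let $y$ be the sum of
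  $x_k$ over the free $k \in T \setminus \{i\}$. Then $(\E y)^2 \le 9q|T|$ and
  $\Var(y) \le q|T|$. Also, $r-1$ is binomial with parameters $|T|-1$ and $q$,
  so $\E[1/r] \le 1/(q|T|)$. By the Cauchy-Schwarz inequality,
  $\E[|y|/\sqrt r] \le \sqrt{10}$. Thus $|y| \le 7\sqrt r/\eps$ with probability
  at least $1 - \eps/2$.

  The function $h_Z$ is an unweighted gate on $r$ variables, and
  $2\widehat{h_Z}(i)$ is the probability that $r-1$ uniform signs sum to $y$.
  This value of the sum is attainable, so when $|y| \le 7\sqrt r/\eps$,
  Stirling's formula gives $\widehat{h_Z}(i) \ge \kappa(\eps)/\sqrt r$. By
  symmetry, all inputs of $h_Z$ have the same coefficient.
\end{proof}

Fix $0 < \eps < 1/4$, and let $\kappa$, $A$ and $\gamma$ be the corresponding
constants. For $F$ as in~\eqref{eq:circuit}, define
\[
  H^z = \sum_{j:\ (h_j)_z \text{ is $\kappa$-central}} a_j (h_j)_z,
  \qquad \tau(z) = \gamma\sqrt{w_1(H^z)}.
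\]
Note that $F_z - H^z$ is monotone. Also, $\tau(z) = 0$ only if $H^z = 0$, and in
that case we use the convention $0/0 = 0$. The scale $\tau(Z)$ may vary wildly
with $Z$. Nevertheless, there is a single function that smooths $\sgn F$ at this
scale.

\begin{proposition}\label{prop:G}
  Suppose that every $h_j$ is moderate and that $F$ never vanishes. Then there
  is a function $G: \{-1,1\}^n \to [-1,1]$ with $GF \ge 0$ such that
  \begin{equation}\label{eq:G-large}
    \Pr\big(|F(X)| \ge 2\tau(Z),\ |G(X)| < 1\big) \le 2\eps
  \end{equation}
  and, for all $0 < t \le q$,
  \begin{equation}\label{eq:G-stable}
    \E[G(f - P_t f)] \le C_\eps (t/q)^{1/5}.
  \end{equation}
\end{proposition}

We construct $G$ by comparing $|F(x)|$ with the conditional distribution of
$\tau(Z)$ given $X = x$. For $u \ge 0$, let
$\chi(u,\tau) = \min\{1, (u/\tau - 1)_+\}$ if $\tau > 0$, and let
$\chi(u,0) = 1_{\{u > 0\}}$. Put
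\begin{align*}
  \rho(x,u) &= \E[\chi(u,\tau(Z)) \mid X = x], \\
  \rho_i(x,u) &= \E[\chi(u,\tau(Z)) \mid X = x,\ Z_i = 0],
\end{align*}
and observe that $\rho_i$ does not depend on $x_i$. For $u \in \R$, let
\[
  \Psi(x,u) = \sgn(u)\,\chi(\rho(x,|u|), \eps), \qquad
  \Psi_i(x,u) = \sgn(u)\,\chi(\rho_i(x,|u|), \eps).
\]
Finally, set $G(x) = \Psi(x, F(x))$ and $G_i(x) = \Psi_i(x, F(x))$. The next two
lemmas control the two parts of
$\partial_i G = \partial_i(G - G_i) + \partial_i G_i$.

\begin{lemma}\label{lem:bessel}
  For every $x$, $\sum_i (G(x) - G_i(x))^2 \le 1/(4\eps^2 q)$.
\end{lemma}

\begin{proof}
  Condition on $X = x$ and set $u = |F(x)|$. Then $\phi = \chi(u, \tau(Z))$ is a
  $[0,1]$-valued function of the independent indicators
  $\xi_i = 1_{\{Z_i = 0\}}$, and
  $\rho_i(x,u) - \rho(x,u) = \Cov(\phi, \xi_i)/q$. By Bessel's inequality,
  $\sum_i \Cov(\phi,\xi_i)^2 \le q\Var(\phi) \le q/4$. The claim follows because
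  $\chi(\cdot, \eps)$ is $(1/\eps)$-Lipschitz.
\end{proof}

\begin{lemma}\label{lem:dominate}
  If every $h_j$ is moderate, then for every $x$ and $i$,
  \[
    \partial_i G_i(x) \le \frac{4}{\eps^2 q}\,
    \E\left[\frac{\partial_i H^Z(x)}{\tau(Z)} \,\middle|\, X = x\right].
  \]
\end{lemma}

\begin{proof}
  If $\partial_i F(x) = 0$ then the left hand side is zero, so assume that
  $\partial_i F(x) > 0$. Let $\Pr'$ and $\E'$ be conditional on $X = x$ and
  $Z_i = 0$. Let $u_0$ be the smallest $u \ge 0$ with
  $\Pr'(\tau(Z) \le u) \ge \eps$. For each $j$ with $\partial_i h_j(x) > 0$,
  Lemma~\ref{lem:central} gives
  \begin{equation}\label{eq:overlap}
    {\Pr}'\big((h_j)_Z \text{ is $\kappa$-central and } \tau(Z) \le u_0\big)
    \ge \eps/2.
  \end{equation}
  There is at least one such $j$, and $\tau(Z) > 0$ on the event
  in~\eqref{eq:overlap}. Hence $u_0 > 0$.

  If $0 \le u < u_0$ then $\rho_i(x,u) \le \Pr'(\tau(Z) \le u) < \eps$, so
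  $\Psi_i(x,\cdot)$ vanishes on $(-u_0, u_0)$. On $(0,\infty)$, each function
  $u \mapsto \chi(u,\tau)$ is continuous and piecewise linear, with derivative
  between $0$ and $2/u$. It follows that $\Psi_i(x,\cdot)$ is
  $2/(\eps u_0)$-Lipschitz. As it does not depend on $x_i$,
  \[
    \partial_i G_i(x) \le \frac{2}{\eps u_0} \sum_j a_j \partial_i h_j(x).
  \]
  Under $\Pr'$ we have $\partial_i (h_j)_Z(x) = \partial_i h_j(x)$,
  so~\eqref{eq:overlap} implies that
  \[
    \E'\left[\frac{\partial_i H^Z(x)}{\tau(Z)}\right]
    \ge \frac{\eps}{2u_0} \sum_j a_j \partial_i h_j(x).
  \]
  Combine the last two bounds. Since $\partial_i H^Z = 0$ when $Z_i \ne 0$,
  removing the conditioning on $Z_i = 0$ produces the factor $1/q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:G}]
  Clearly $|G| \le 1$ and $GF \ge 0$. If $|G(x)| < 1$ then, since $F(x) \ne 0$,
  \[
    \Pr(|F(x)| \ge 2\tau(Z) \mid X = x) \le \rho(x, |F(x)|) < 2\eps.
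  \]
  This proves~\eqref{eq:G-large}.

  For~\eqref{eq:G-stable}, let $U = \int_0^t P_s f\,ds$. Then $U$ is monotone,
  $0 \le U \le t$, and $\calL U = f - P_t f$. From
  $|S|\hat U(S) = (1 - e^{-t|S|})\hat f(S)$ we get
  \begin{equation}\label{eq:U}
    \sum_S |S|^2 \hat U(S)^2 \le 1, \qquad
    \sum_i \E(\partial_i U)^2 = \sum_S |S| \hat U(S)^2 \le t.
  \end{equation}
  Now write
  \[
    \E[G(f - P_t f)] = \sum_i \E[\partial_i(G - G_i)\,\partial_i U]
    + \sum_i \E[\partial_i G_i\,\partial_i U].
  \]
  Each $\partial_i$ is a contraction in $L_2$, so the first sum is at most
  $\sqrt{t/q}/(2\eps)$ by Lemma~\ref{lem:bessel} and~\eqref{eq:U}. In the second
  sum we have $\partial_i U \ge 0$. Applying Lemma~\ref{lem:dominate} and then
  conditioning on $Z$,
  \begin{equation}\label{eq:second}
    \sum_i \E[\partial_i G_i\,\partial_i U]
    \le \frac{4}{\eps^2 q}\, \E \sum_i
        \frac{\partial_i H^Z(X)\,\partial_i U(X)}{\tau(Z)}
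    = \frac{4}{\eps^2 q}\, \E \frac{\inr{H^Z}{\calL U_Z}}{\tau(Z)},
  \end{equation}
  where $\inr{\cdot}{\cdot}$ is the $L_2$ inner product and $\calL$ is applied
  after restricting.

  Fix $z$ and $\eta > 0$, and write $H = H^z$ and $\sigma = \tau(z)/\gamma$.
  Lemma~\ref{lem:cov} gives $\Var(H) \le A\sigma^2$ and
  $\|H - P_\eta H\|_2^2 \le \E[H(H - P_\eta H)] \le A\sqrt\eta\,\sigma^2$. The
  operator $P_\eta\calL$ has norm at most $1/\eta$, and so
  \begin{align*}
    \inr{H}{\calL U_z}
    &= \inr{H - P_\eta H}{\calL U_z} + \inr{H - \E H}{P_\eta \calL U_z} \\
    &\le \sqrt A\,\sigma\big(\eta^{1/4}\|\calL U_z\|_2 + t/\eta\big).
  \end{align*}
  If $R$ is the set of free coordinates of $Z$, then~\eqref{eq:U} implies that
  \[
    \E\|\calL U_Z\|_2^2 = \sum_S \hat U(S)^2\, \E|S \cap R|^2
    \le q^2 + qt \le 2q^2.
  \]
  Hence~\eqref{eq:second} is at most
  $\frac{4\sqrt A}{\eps^2\gamma}\big(\sqrt2\,\eta^{1/4} + \frac{t}{q\eta}\big)$.
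  It remains to take $\eta = (t/q)^{4/5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
  Suppose first that every $h_j$ is moderate. By decreasing $\theta$ slightly,
  we can arrange that $F$ never vanishes without changing $f$. Define $\eta$ by
  $q(1 - e^{-\eta}) = 1 - e^{-t}$; then $\eta \le 2t/q$. Obtain $Y$ from $X$ by
  resampling each free coordinate of $Z$ with probability $1 - e^{-\eta}$. Then
  $(X,Y)$ has the law of $(X,X^t)$, and $(Y,Z)$ has the law of $(X,Z)$.

  Applying Proposition~\ref{prop:jump} to $F_Z$ and $H^Z$, conditionally on $Z$,
  \[
    \Pr\big(f(X) \ne f(Y),\ |F(X) - F(Y)| < 4\tau(Z)\big)
    \le C_\eps\Big(\sqrt{\E w_1(f_Z)} + \sqrt{t/q}\Big).
  \]
  If instead $|F(X) - F(Y)| \ge 4\tau(Z)$, then one of $|F(X)|$ and $|F(Y)|$ is
  at least $2\tau(Z)$. By~\eqref{eq:G-large}, outside an event of probability at
  most $4\eps$ this forces $|G(X)| + |G(Y)| \ge 1$. Since $GF \ge 0$,
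  \[
    (G(X) - G(Y))(f(X) - f(Y)) = (|G(X)| + |G(Y)|)\,1_{\{f(X) \ne f(Y)\}}.
  \]
  The left hand side has mean $2\E[G(f - P_t f)]$, so~\eqref{eq:G-stable} gives
  \[
    \Pr\big(f(X) \ne f(Y),\ |F(X) - F(Y)| \ge 4\tau(Z)\big)
    \le 4\eps + 2C_\eps (t/q)^{1/5}.
  \]
  This proves the theorem for moderate gates, even without its last term.

  In general, we may assume that $\delta = Me^{-1/q} \le 1$. By Hoeffding's
  inequality, a gate that is not moderate differs from a constant with
  probability at most $e^{-1/q}$. Replacing these gates by constants gives a
  function $\tilde f$ with moderate gates and $\Pr(f \ne \tilde f) \le \delta$.
  The theorem follows because $\Sens_t(f) \le \Sens_t(\tilde f) + 2\delta$ and
  $\E w_1(\tilde f_Z) \le 2\E w_1(f_Z) + 2\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:two-intro}}\label{sec:scales}

It remains to find a scale at which $\E w_1(f_Z)$ is small. We use the formula
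for the first-level weight of a random restriction that underlies~\cite{MN};
restrictions were used for a similar purpose by Bourgain~\cite{Bourgain}.

\begin{lemma}\label{lem:scales}
  For $f: \{-1,1\}^n \to \{0,1\}$, write $W(q) = \E w_1(f_Z)$. If
  $q_k = 2^{-k}q_0$ and $q_0 \le 1/2$, then $\sum_{k \ge 0} W(q_k) \le 1$.
\end{lemma}

\begin{proof}
  A set $S$ contributes to the first level of $f_Z$ when exactly one of its
  elements is free. By orthogonality in the fixed coordinates,
  \[
    W(q) = \sum_{S \ne \emptyset} q|S|(1-q)^{|S|-1}\hat f(S)^2.
  \]
  For $s \ge 1$ we have
  $q_k s(1-q_k)^{s-1} \le 2q_k s e^{-q_k s} \le 4\int_{q_{k+1}s}^{q_k s} e^{-u}\,du$.
  Summing over $k$ gives $\sum_k W(q_k) \le 4\Var(f) \le 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two-intro}]
  Let $0 < \eps < 1/4$, and choose an integer $N \ge 8$ with
  $C_\eps N^{-1/2} \le \eps$. Set $q_0 = 1/\log(NM) \le 1/2$. By
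  Lemma~\ref{lem:scales}, there is some $k < N$ with $W(q_k) \le 1/N$. We also
  have $Me^{-1/q_k} \le 1/N$. If
  \[
    t \le \frac{2^{-N}N^{-5/2}}{\log(NM)},
  \]
  then $(t/q_k)^{1/5} \le N^{-1/2}$, and Theorem~\ref{thm:two} gives
  $\Sens_t(f) \le 7\eps$. Since $N$ depends only on $\eps$ and $M \ge 2$, this
  proves the claim after rescaling $\eps$.
\end{proof}

\section{Deeper circuits}

For a non-constant boolean function $g$, write
$r_t(g) = \Cov(g, P_t g)/\Var(g)$, which lies in $[0,1]$.

\begin{theorem}\label{thm:deep}
  Fix $D \ge 2$ and let $\alpha = 2^{D-1}-1$. For all sufficiently large
  $\lambda$ there is a read-once circuit of unweighted monotone threshold gates,
  of depth $D$ and with at most $e^{8D\lambda}$ nodes (gates and inputs), whose
  output $f$ satisfies $\Var(f) \ge 1/5$ and
  \[
    \Cov(f, P_t f) \le
    2\exp\left(-c_D \min\Big\{\sqrt\lambda,\ (t\lambda^\alpha)^{2^{1-D}}\Big\}\right)
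  \]
  for all $t \in [\lambda^{-\alpha}, 1]$. Here $c_D > 0$ depends only on $D$.
\end{theorem}

Composing majorities and tribes in order to amplify noise is a familiar
idea~\cite{BL,MO}. Our construction rests on the fact that a single threshold
gate can do the work of both. If its inputs have correlation $1-\phi$ with their
noisy copies, a large majority gate turns $\phi$ into about $\sqrt\phi$. Moving
the threshold $\sqrt\lambda$ standard deviations from the mean improves this to
about $\sqrt{\lambda\phi}$, and the next layer needs a fan-in of only
$e^{O(\lambda)}$ to compensate for the bias.

\subsection{Proof of Theorem~\ref{thm:deep}}

Let $k = \lceil e^{8\lambda} \rceil$. Given a boolean function $g$ with mean $p$,
define a function of $k$ disjoint blocks of variables by
\[
  g'(x^{(1)}, \dots, x^{(k)}) = 1 \quad \text{if and only if} \quad
  \sum_{i=1}^k g(x^{(i)}) \ge kp + \sqrt{\lambda k p(1-p)}.
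\]

\begin{proposition}\label{prop:layer}
  There are universal constants $c_0, \lambda_0 > 0$ such that if
  $\lambda \ge \lambda_0$ and $e^{-\lambda} \le \E g \le 1/2$, then
  $e^{-\lambda} \le \E g' \le e^{-\lambda/2}$. If in addition
  $\phi = 1 - r_t(g)$ is at least $e^{-\lambda}$, then
  \[
    r_t(g') \le \exp\big(-c_0\sqrt{\lambda\phi}\big).
  \]
\end{proposition}

We first prove the corresponding Gaussian estimate.

\begin{lemma}\label{lem:gaussian}
  There is a universal $c_0 > 0$ such that if $N_1$ and $N_2$ are standard
  Gaussians, jointly Gaussian with correlation $1 - \phi \in [0,1]$, then
  \[
    \Pr\big(N_2 \ge \sqrt\lambda \,\big|\, N_1 \ge \sqrt\lambda\big)
    \le \exp\big(-2c_0\sqrt{\lambda\phi}\big).
  \]
\end{lemma}

\begin{proof}
  Write $N_1$ and $N_2$ as $\sqrt{1-\phi/2}\,U \pm \sqrt{\phi/2}\,V$, where $U$
  and $V$ are independent standard Gaussians. Since
  $(1-\phi/2)^{-1/2} \ge 1 + \phi/4$, the event $N_1, N_2 \ge \sqrt\lambda$
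  implies that
  \[
    U \ge \sqrt\lambda + \sqrt\lambda\,\phi/4 + \sqrt{\phi/2}\,|V|.
  \]
  For $a, u \ge 0$ we have $\Pr(U \ge a + u) \le e^{-au}\Pr(U \ge a)$. With
  $s = \sqrt{\lambda\phi}$, the conditional probability is therefore at most
  $e^{-s^2/4}\,\E e^{-s|V|/\sqrt2}$. For $s \ge 1$, the first factor is at most
  $e^{-s/4}$. For $s \le 1$, convexity bounds the second factor by
  $1 - s(1 - \E e^{-|V|/\sqrt2})$.
\end{proof}

To transfer this to the cube, we use the two-dimensional case of the
Berry-Esseen theorem of Bentkus~\cite{Bentkus}:

\begin{theorem}\label{thm:bentkus}
  Let $V_1, \dots, V_k$ be independent, identically distributed vectors in
  $\R^2$ with mean zero and identity covariance, and let $\Gamma$ be a standard
  Gaussian vector. There is a universal $C$ such that for every convex
  $K \subset \R^2$,
  \[
    \Big|\Pr\Big(k^{-1/2}\sum_i V_i \in K\Big) - \Pr(\Gamma \in K)\Big|
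    \le \frac{C\,\E|V_1|^3}{\sqrt k}.
  \]
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:layer}]
  The function $\xi = (g-p)/\sqrt{p(1-p)}$ satisfies
  $|\xi| \le p^{-1/2} \le e^{\lambda/2}$. By the one-dimensional Berry-Esseen
  theorem, $\E g' = \Pr(N_1 \ge \sqrt\lambda) + O(e^{-3\lambda})$. Since
  $\Pr(N_1 \ge \sqrt\lambda) \sim e^{-\lambda/2}/\sqrt{2\pi\lambda}$, the first
  claim follows.

  The covariance matrix of $(\xi(X), \xi(X^t))$ has smallest eigenvalue $\phi$.
  Normalizing this vector to have identity covariance gives a vector $V$ with
  $|V|^2 \le 2/(p\phi) \le 2e^{2\lambda}$ and $\E|V|^2 = 2$. Hence
  $\E|V|^3 \le 3e^\lambda$, and Theorem~\ref{thm:bentkus} gives
  \[
    \E[g' P_t g'] = \Pr(N_1, N_2 \ge \sqrt\lambda) + O(e^{-3\lambda}).
  \]
  With $s = \sqrt{\lambda\phi}$, Lemma~\ref{lem:gaussian} now implies that
  \[
    r_t(g') \le \frac{\E[g' P_t g']}{\E g'} \le e^{-2c_0 s} + O(e^{-2\lambda}).
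  \]
  Finally, $e^{-\lambda/2} \le s \le \sqrt\lambda$, and so
  \[
    e^{-c_0 s} - e^{-2c_0 s} \ge c_0 s e^{-2c_0 s}
    \ge c_0 e^{-\lambda/2 - 2c_0\sqrt\lambda}.
  \]
  For large $\lambda$, this exceeds the error term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deep}]
  In this proof, $c$ denotes positive constants that depend only on $D$. Let
  $g_0 = 1_{\{x_1 = 1\}}$ and $g_{d+1} = g_d'$. By Proposition~\ref{prop:layer},
  $e^{-\lambda} \le \E g_d \le e^{-\lambda/2}$ for all $d \ge 1$. Put
  $p = \E g_{D-1}$, and let $f$ be the OR of $N = \lceil 1/p \rceil$ copies of
  $g_{D-1}$ on disjoint blocks. This circuit has depth $D$, and its number of
  nodes is at most
  \[
    2Nk^{D-1} \le 2^{D+1}e^{(8D-7)\lambda} \le e^{8D\lambda}.
  \]
  Since $\Pr(f = 0) = (1-p)^N \to 1/e$, we have $\Var(f) \ge 1/5$ for large
  $\lambda$.

  Fix $t \in [\lambda^{-\alpha}, 1]$ and let $\phi_d = 1 - r_t(g_d)$. We claim
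  that for $0 \le d \le D-2$,
  \begin{equation}\label{eq:phi}
    \phi_d \ge c\min\big\{1,\ \lambda(t/\lambda)^{2^{-d}}\big\}.
  \end{equation}
  For $d = 0$, this holds because $\phi_0 = 1 - e^{-t} \ge t/2$.
  If~\eqref{eq:phi} holds for $d$, then $\phi_d \ge ct \ge e^{-\lambda}$, and
  Proposition~\ref{prop:layer} gives
  \begin{equation}\label{eq:r}
    r_t(g_{d+1}) \le
    \exp\Big(-c\min\big\{\sqrt\lambda,\ \lambda(t/\lambda)^{2^{-d-1}}\big\}\Big).
  \end{equation}
  This implies~\eqref{eq:phi} for $d+1$, which completes the induction.

  Write $r = r_t(g_{D-1})$. One copy of $g_{D-1}$ vanishes at both $X$ and $X^t$
  with probability $(1-p)^2 + rp(1-p)$. Hence
  \[
    \Cov(f, P_t f) = \big((1-p)^2 + rp(1-p)\big)^N - (1-p)^{2N} \le Npr \le 2r.
  \]
  Now apply~\eqref{eq:r} with $d = D-2$, noting that
  $\lambda(t/\lambda)^{2^{1-D}} = (t\lambda^\alpha)^{2^{1-D}}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:deep-intro}}

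Take $f$ from Theorem~\ref{thm:deep} with $\lambda = (\log M)/(8D)$. Its circuit
is a tree with at most $M$ nodes, so it has at most $M$ gates and at most $M$
wires. Split the integral defining $J(f)$ at $\lambda^{-\alpha}$ and at $1$. The
first part is at most $\lambda^{-\alpha}$. The second is at most
\[
  2\lambda^{-\alpha}\int_0^\infty \exp\big(-c_D u^{2^{1-D}}\big)\,du
  + 2e^{-c_D\sqrt\lambda}.
\]
For $t \ge 1$ we have $\Cov(f, P_t f) \le e^{1-t}\Cov(f, P_1 f)$. Since
$\alpha 2^{1-D} \ge 1/2$, the third part is at most $2e^{-c_D\sqrt\lambda}$.
Altogether $J(f) \le C_D(\log M)^{-\alpha}$. \qed

\begin{thebibliography}{99}

\bibitem{BL} M.~Ben-Or and N.~Linial. Collective coin flipping. In
\emph{Randomness and Computation}, pages 91--115, 1989.

\bibitem{BKS} I.~Benjamini, G.~Kalai, and O.~Schramm. Noise sensitivity of
Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES},
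90:5--43, 1999.

\bibitem{Bentkus} V.~Bentkus. On the dependence of the Berry-Esseen bound on
dimension. \emph{J. Statist. Plann. Inference}, 113:385--402, 2003.

\bibitem{Boppana} R.~Boppana. The average sensitivity of bounded-depth circuits.
\emph{Inform. Process. Lett.}, 63:257--261, 1997.

\bibitem{Bourgain} J.~Bourgain. On the distribution of the Fourier spectrum of
Boolean functions. \emph{Israel J. Math.}, 131:269--276, 2002.

\bibitem{HG} J.~H{\aa}stad and M.~Goldmann. On the power of small-depth
threshold circuits. \emph{Comput. Complexity}, 1:113--129, 1991.

\bibitem{Kalai} G.~Kalai. Three puzzles on mathematics, computation, and games.
In \emph{Proc. ICM 2018}. arXiv:1801.02602.

\bibitem{Kane} D.~M. Kane. The average sensitivity of an intersection of half
spaces. In \emph{Proc. STOC}, pages 437--440, 2014.

\bibitem{Ledoux} M.~Ledoux. Semigroup proofs of the isoperimetric inequality in
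Euclidean and Gauss space. \emph{Bull. Sci. Math.}, 118:485--510, 1994.

\bibitem{LMN} N.~Linial, Y.~Mansour, and N.~Nisan. Constant depth circuits,
Fourier transform, and learnability. \emph{J. ACM}, 40:607--620, 1993.

\bibitem{MN} E.~Mossel and J.~Neeman. Noise stability and correlation with half
spaces. arXiv preprint, March 2016.

\bibitem{MO} E.~Mossel and R.~O'Donnell. On the noise sensitivity of monotone
functions. \emph{Random Structures Algorithms}, 23:333--350, 2003.

\bibitem{Newman} C.~M. Newman. Normal fluctuations and the FKG inequalities.
\emph{Comm. Math. Phys.}, 74:119--128, 1980.

\bibitem{OW} R.~O'Donnell and K.~Wimmer. Approximation by DNF: examples and
counterexamples. In \emph{Proc. ICALP}, 2007.

\bibitem{Peres} Y.~Peres. Noise stability of weighted majority.
arXiv:math/0412377, 2004.

\bibitem{QYZZ} M.~Qin, P.~Yao, M.~Zhao, and H.~Zhou. Fooling thresholds of
halfspaces. arXiv:2609.21329, 2026.

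\bibitem{RST} B.~Rossman, R.~A. Servedio, and L.-Y. Tan. An average-case depth
hierarchy theorem for Boolean circuits. arXiv:1504.03398, 2015.

\bibitem{SS} O.~Schramm and J.~E. Steif. Quantitative noise sensitivity and
exceptional times for percolation. \emph{Ann. of Math.}, 171:619--672, 2010.

\bibitem{Yao} A.~C. Yao. Circuits and local computation. In \emph{Proc. STOC},
1989.

\end{thebibliography}

\paragraph{Correction to Section 2.1.}
The first sentence of that section is incorrect as stated: since
Theorem~\ref{thm:two-intro} holds, the tribes function does not contradict the
inequality of Theorem~\ref{thm:two} with $f$ in place of $f_Z$. What tribes
shows is only that a function of the form~\eqref{eq:circuit} need not itself be
correlated with any half-space, so that the correlation has to be sought in its
restrictions. No proof depends on that section.

\end{document}
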